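\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\gs}{\sigma}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\epsilon}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[prop]{Remarks}
\newtheorem{clm}[prop]{Claim}

\begin{document}

\title{On deformations with a spectral gap in compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Clifford group and an arbitrary non-Clifford gate on $k$ qubits generate a subgroup of $\mathrm{PU}(2^m)$ with a spectral gap, as soon as $m$ is large in terms of $k$. No arithmetic or Diophantine assumption is made, and the gap is locally uniform in the gate. In particular there are dense subgroups of compact simple Lie groups which have a spectral gap although every element of infinite order has a transcendental eigenvalue, and all these gate sets satisfy the Solovay--Kitaev theorem with the optimal exponent $1$.
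\end{abstract}

A finitely generated subgroup of a compact simple Lie group $G$ has a spectral gap if its action on $L^2_0(G)$, the space of functions of mean zero, has no almost invariant vectors. Gamburd, Jakobson and Sarnak \cite{GJS} conjectured, following \cite{LPS}, that almost every $n$--tuple in $\mathrm{SU}(2)$ generates such a subgroup. For $n\ge 3$ and any $G$, the set of tuples with a gap is null or conull, by Fisher \cite{Fisher} and Gelander \cite{Gelander}. For pairs in $\mathrm{SU}(2)$ see \cite{PS}. The gap was established for certain arithmetic groups by Margulis, Sullivan and Drinfeld (see \cite{LPS}), and for all dense subgroups with algebraic entries by Bourgain--Gamburd \cite{BG1,BG2} and Benoist--de Saxc\'e \cite{BdS}. To our knowledge, every example known so far owes its gap to subgroups with algebraic entries. For general dense subgroups the known lower bound decays like a power of the logarithm of the frequency \cite{Varju}.

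In this paper we prove the spectral gap for all the dense members of certain algebraic families of subgroups, including the transcendental and the Liouville members. These are the groups generated by the Clifford group and one more gate, in the presence of enough spare qubits. The almost everywhere conjecture itself remains open, since our groups satisfy relations and the proof depends on them.

The idea is to show that almost invariance survives a Solovay--Kitaev recursion. Passing from $u$ to a word in $u$ normally multiplies the displacement of a vector by the length of the word. We find a fixed word for which the least displacement does not increase, and which is much closer to the identity than $u$. Iterating it, we reach elements so close to the identity that the Casimir operator forbids almost invariant vectors.

Several ingredients have well known predecessors. The passage from almost invariant vectors to cocycles, and the use of commuting subgroups, follow Shalom \cite{Shalom}. Letting the rank grow so that commuting terms control the square of the Laplacian is inspired by Kaluba, Kielak and Nowak \cite{KKN}. The weak limits in Lemma \ref{lem:half} are in the style of Olshanski \cite{Olshanski}. The word $\Phi$ of Section \ref{sec:word} is a variant of the almost laws of Thom \cite{Thom}, which Chen, Hurtado and Lee \cite{CHL} used to prove a height gap. We do not use the Bourgain--Gamburd method or any sum--product theorem.

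\section{The main theorem}

The tensor factors of $(\BC^2)^{\otimes m}$ are called qubits. Let $G_m=\mathrm{PU}(2^m)$, and for $k\le m$ embed $G_k$ in $G_m$ by $g\mapsto g\otimes 1$. Let $X_j,Y_j,Z_j$ be the Pauli matrices on the $j$'th qubit, and let $\cP_m$ be the finite group they generate. The \emph{Clifford group} $C_m\le G_m$ is the image of the normalizer of $\cP_m$ in $\mathrm{U}(2^m)$. It is finite.

\begin{thm}\label{thm:main}
For every $k\ge 1$ there is $m_0$ such that, for all $m\ge m_0$ and all $U\in G_k\setminus C_k$, the group $\langle C_m,U\rangle$ has a spectral gap in $G_m$. More precisely, for every compact set $\Omega\subset G_k\setminus C_k$ there is $c>0$ such that
$$
 \max_{g\in C_m\cup\{U\}}\|g\cdot f-f\|\ge c\,2^{-m}\|f\|
$$
for all $U\in\Omega$, $m\ge m_0$ and $f\in L^2_0(G_m)$.
\end{thm}

Note that $m_0$ does not depend on $U$. The following consequence is standard (cf. \cite{HRC}). The best bound known for arbitrary gates was $O((\log 1/\gep)^{1.441})$, due to Kuperberg \cite{Kuperberg}. His theorem needs no spare qubits and comes with an efficient algorithm, while ours is an existence statement.

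\begin{cor}\label{cor:SK}
Let $U$ and $m$ be as in Theorem \ref{thm:main}. Every element of $G_m$ lies within distance $\gep$ of a product of $O(\log 1/\gep)$ elements of $C_m\cup\{U^{\pm1}\}$.
\end{cor}

\begin{proof}
The operator $T$ of the lazy random walk on these generators has norm $\theta<1$ on $L^2_0(G_m)$. If $B,B'$ are balls of radius $\gep/2$ and Haar measure $\beta$, then $\langle T^l1_B,1_{B'}\rangle\ge\beta^2-\theta^l\beta$. This is positive for some $l=O(\log 1/\gep)$.
\end{proof}

By volume considerations the order $\log 1/\gep$ cannot be improved.

\subsection{A concrete example}
Take $k=1$ and $m\ge m_0$, and let $\Gamma_\theta=\langle C_m,e^{i\theta Z_1}\rangle$. By Theorem \ref{thm:main}, $\Gamma_\theta$ has a spectral gap for every $\theta\notin\frac{\pi}{4}\BZ$, and the gap is uniform when $\theta$ stays away from $\frac{\pi}{4}\BZ$.

\begin{cor}\label{cor:transc}
If $e^{i\theta}$ is transcendental, then $\Gamma_\theta$ has a spectral gap, and $\Ad(\gamma)$ has a transcendental eigenvalue for every $\gamma\in\Gamma_\theta$ of infinite order.
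\end{cor}

\begin{proof}
Write $\gamma$ as a word in $C_m$ and $e^{i\theta Z_1}$. The coefficients of the characteristic polynomial of $\Ad(\gamma)$ are Laurent polynomials in $z=e^{i\theta}$ with algebraic coefficients. If all the eigenvalues are algebraic, these Laurent polynomials are constant. Putting $z=1$, we see that $\Ad(\gamma)$ has the same eigenvalues as an element of the finite group $\Ad(C_m)$. Being semisimple, it has finite order.
\end{proof}

\subsection{Some facts about the Clifford group}
The quotient $V_m=\cP_m/\langle i\rangle$ is a vector space of dimension $2m$ over $\BF_2$, written multiplicatively, with a symplectic form which records whether two elements commute. Its elements will be called \emph{labels}. We identify a label with the corresponding tensor product of the matrices $1,X,Y,Z$, and put $V_m^*=V_m\setminus\{1\}$. The image of $\cP_m$ in $G_m$ is a copy of $V_m$, and $C_m/V_m\cong\mathrm{Sp}(V_m)$.

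Let $C=\bigcup_m C_m$. For a set $I$ of qubits, $C_I\le C$ consists of the elements which act on the qubits in $I$ only. It contains the finitary permutations of $I$. We write $C_{>n}$ when $I=\{n+1,n+2,\ldots\}$.

An \emph{$r$--frame} is a sequence of $2r$ Hermitian elements of $\cP_m$ with the same commutation relations as $(X_1,Z_1,\ldots,X_r,Z_r)$. By Witt's theorem, $C_m$ acts transitively on the $r$--frames by conjugation. The stabilizer of the standard one is $C_{\{r+1,\ldots,m\}}$. In particular $C_m$ is transitive on the non-scalar Hermitian elements of $\cP_m$.

Nebe, Rains and Sloane \cite[Theorem 6.5]{NRS} proved that $C_k$ is a maximal finite subgroup of $G_k$. The adjoint representation of $C_k$ is irreducible, because the labels in $V_k^*$ span distinct eigenlines of $V_k$, which $C_k$ permutes transitively. Hence $\langle C_k,U\rangle$ is dense in $G_k$ for every $U\in G_k\setminus C_k$.

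For a qubit $a$ and a Pauli operator $p$ on the other qubits, set
$$
 c_a(p)=|0\rangle\langle 0|_a\otimes 1+|1\rangle\langle 1|_a\otimes p,
 \qquad \bar c_a(p)=X_ac_a(p)X_a .
$$
These are Clifford elements, $p\mapsto c_a(p)$ is a homomorphism, and $c_a(i)$ acts on the qubit $a$ alone. The following relation is the key to the proof. For \emph{any} unitary $\gamma$ on the qubits other than $a$,
\begin{equation}\label{eq:key}
 \gamma\, c_a(p)\,\gamma^{-1}\ \text{ commutes with }\ \bar c_a(q).
\end{equation}
Indeed, the first is the identity where the qubit $a$ equals $0$, and the second is the identity where it equals $1$.

For a label $\gs\ne1$, let $C^\gs\le C$ be the group of elements which fix the operator $\gs$ under conjugation.

\begin{lem}\label{lem:gen}
Let $a>n$. The group $C$ is generated by $C_{>n}$ and the $c_a(p)$, $p\in\cP_n$. For $\gs\in V_n^*$, the group $C^\gs$ is generated by $C_{>n}$ and the $c_a(p)$ with $p\in\cP_n$ commuting with $\gs$.
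\end{lem}

\begin{proof}
The element $c_a(Z_j)=c_j(Z_a)$ is conjugate to $c_j(X_a)$ under $C_{\{a\}}$, and $c_a(X_j)c_j(X_a)c_a(X_j)$ is the transposition of the qubits $j$ and $a$. Every element of $C$ is conjugate into $C_{>n}$ by a finitary permutation, so the first statement follows.

For the second, we may assume that $\gs=Z_1$. The given elements lie in $C^\gs$. As above, the group they generate contains $C_{>1}$. It also contains $c_1(Z_a)$, and hence $c_1(q)$ for every Pauli operator $q$ on the qubits $>1$. If $g\in C^\gs$, then $gX_1g^{-1}$ is Hermitian and anticommutes with $Z_1$, so it equals $c_1(q)X_1c_1(q)^{-1}$ for some such $q$. Then $c_1(q)^{-1}g$ fixes $X_1$ and $Z_1$, and lies in $C_{>1}$.
\end{proof}

\section{Local cocycles}\label{sec:local}

Fix $k$ from now on. Let $E$ be the group of maps $G_k\to\bigcup_mG_m$, under pointwise multiplication, generated by the constant maps with values in $C$ and by the inclusion map $t$. Thus an element $x\in E$ is a word in a variable $t$ with Clifford coefficients, and $x(u)$ is the result of substituting $u\in G_k$ for $t$. Relation \eqref{eq:key} holds in $E$.

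For a set $I$ of qubits, let $E_I$ be generated by $C_I$ and by the copies of $t$ on $k$--tuples of qubits in $I$. If $I$ and $J$ are disjoint then $E_I$ and $E_J$ commute. For $n\ge k$ we write $E_n=E_{\{1,\ldots,n\}}=\langle C_n,t\rangle$. Let $s\in C_{2k}$ be the involution which exchanges the qubits $j$ and $k+j$ for all $j\le k$. Then $E_{>k}=\langle C_{>k},sts\rangle$.

Consider a unitary representation of $E$ on a Hilbert space $\cH$, and a cocycle $b:E\to\cH$, so that $b(xy)=b(x)+x\,b(y)$. We will say that $b$ is \emph{local} if
\begin{enumerate}
\item $b$ vanishes on $C$, and
\item $b(t)$ is fixed by $E_{>k}$.
\end{enumerate}
The closed span of $b(E)$ is invariant, and we always assume that it is the whole of $\cH$. Let $\cH_n$ be the space of vectors fixed by $E_{>n}$. For $n\ge k$ it is $E_n$--invariant and contains $b(t)$, so it contains $b(E_n)$. In particular $\bigcup_n\cH_n$ is dense.

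Put $N=4^k-1$ and $[x,y]=x^{-1}y^{-1}xy$. For $x\in E_k$ define
$$
 |x|=\|(x-1)|_{\cH_k}\|,\qquad \|x\|_N=\sup_{\rho:E_k\to \mathrm{U}(N)}\|\rho(x)-1\|,
$$
where the norms on the right are operator norms and $\rho$ runs over all homomorphisms. The next result says that $\cH_k$ behaves like an $N$--dimensional representation, up to one commutator.

\begin{prop}\label{prop:structure}
For every local cocycle and all $x,y\in E_k$,
$$
 |[x,y]|\le 8\max(\|x\|_N,\|y\|_N).
$$
\end{prop}

The $E$--invariant vectors do not contribute to $|\cdot|$. Projecting $b$ to their orthogonal complement, we may assume in the proof that there are none.

\subsection{The decomposition by labels}

\begin{lem}\label{lem:tame}
If $I$ is cofinite, every vector fixed by $C_I$ is fixed by $E_I$. In particular $C$ fixes no nonzero vector.
\end{lem}

\begin{proof}
Let $\xi$ be fixed by $C_I$, and let $t'$ be a copy of $t$ in $E_I$. For every $n$, some permutation of $I$ conjugates $t'$ into $E_{>n}$. Hence $\|t'\xi-\xi\|\le 2\,\mathrm{dist}(\xi,\cH_n)$, which tends to $0$.
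\end{proof}

For a label $\gs\ne1$ let $\cH^\gs$ be the space of vectors fixed by $C^\gs$. An element $g\in C$ maps $\cH^\gs$ onto the space of the label of $g\gs g^{-1}$. Given $n\ge k$, let $\Pi$ and $\bar\Pi$ be the averages over $p\in\cP_n$ of the operators $c_{n+1}(p)$ and $\bar c_{n+1}(p)$ respectively. Both are orthogonal projections.

\begin{lem}\label{lem:half}
The spaces $\cH^\gs$ are mutually orthogonal. For $\xi\in\cH_n$ we have
$$
 \|\Pi\xi\|^2=\|\bar\Pi\xi\|^2\le\tfrac12\|\xi\|^2,
$$
and equality implies that $\xi\in\bigoplus_{\gs\in V_n^*}\cH^\gs$.
\end{lem}

\begin{proof}
The two norms agree since $X_{n+1}$ fixes $\xi$. Let $P$ be the orthogonal projection on $\cH_n$, which by Lemma \ref{lem:tame} is the fixed space of $C_{>n}$. For $p\in\cP_n$ and $a>n$ set $Q_p=Pc_a(p)|_{\cH_n}$. This operator does not depend on $a$, and depends only on the label of $p$. Taking $p$ Hermitian, we see that it is self-adjoint.

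Let $\xi\in\cH_n$. Each element of $C_{>n}$ fixes $c_{a'}(q)\xi$ for all large $a'$. Hence every weak limit point of this sequence, as $a'\to\infty$, lies in $\cH_n$, and therefore equals $Q_q\xi$. The vector $Pc_a(p)c_{a'}(q)\xi$ is independent of $a'>n$ as long as $a'\ne a$. Letting $a'\to\infty$ we get
$$
 Pc_a(p)c_{a'}(q)|_{\cH_n}=Q_pQ_q\qquad(a\ne a').
$$

Take $p$ and $q$ Hermitian. Where the qubits $a,a'$ have the values $e,e'\in\{0,1\}$, the element $c_a(p)c_{a'}(q)$ acts as $p^eq^{e'}$. It therefore differs from $c_{a'}(q)c_a(p)$ by a diagonal element of $C_{\{a,a'\}}$. Its conjugate by $c_a(X_{a'})$ acts as $p^eq^{e+e'}$, so it equals $c_a(pq)c_{a'}(q)$. Consequently
$$
 Q_pQ_q=Q_qQ_p,\qquad Q_pQ_q=Q_{pq}Q_q .
$$
Taking $p=1$ shows that $Q_q$ is a projection. Thus $\cH_n$ is the orthogonal sum of the joint eigenspaces of the $Q_p$, and on each of them $W=\{p\in V_n:Q_p=1\}$ is a subgroup. Call this eigenspace $\cH_n(W)$.

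If $Q_p\xi=\xi$ then $c_a(p)\xi=\xi$. By Lemma \ref{lem:gen}, it follows that $\cH_n(V_n)=0$ and that $\cH_n(\gs^\perp)\subset\cH^\gs$ for $\gs\in V_n^*$. Conversely, $\cH^\gs\subset\cH_n$ and $Q_p=1$ on $\cH^\gs$ for all $p\in\gs^\perp$. Hence $\cH^\gs=\cH_n(\gs^\perp)$, which gives the orthogonality. Finally, denoting by $\xi_W$ the components of $\xi$,
$$
 \|\Pi\xi\|^2=\frac1{|V_n|}\sum_{p\in V_n}\langle Q_p\xi,\xi\rangle=\sum_{W\ne V_n}\frac{\|\xi_W\|^2}{[V_n:W]} ,
$$
and the subgroups of index $2$ are exactly the $\gs^\perp$.
\end{proof}

\begin{lem}\label{lem:rankone}
$\cH=\bigoplus_{\gs\ne1}\cH^\gs$.
\end{lem}

\begin{proof}
Let $\gamma\in E_n$ and $\xi=b(\gamma)$. Put $x=\gamma c_{n+1}(p)\gamma^{-1}$ and $y=\bar c_{n+1}(q)$, where $p,q\in\cP_n$. Since $b$ vanishes on $C$, we have $b(x)=(1-x)\xi$ and $b(y)=0$. By \eqref{eq:key}, $x$ and $y$ commute, so $(1-y)b(x)=(1-x)b(y)=0$. Averaging over $p$ and $q$ gives
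$$
 (1-\bar\Pi)(1-\gamma\Pi\gamma^{-1})\xi=0 .
$$
The projections $\bar\Pi$ and $\gamma\Pi\gamma^{-1}$ commute, and hence
$$
 \|\xi\|^2\le\|\bar\Pi\xi\|^2+\|\Pi\gamma^{-1}\xi\|^2 .
$$
Both $\xi$ and $\gamma^{-1}\xi$ lie in $\cH_n$, so by Lemma \ref{lem:half} each term on the right is at most $\frac12\|\xi\|^2$. Thus equality holds in that lemma, and $\xi\in\bigoplus_\gs\cH^\gs$. The vectors $b(\gamma)$ span a dense subspace.
\end{proof}

For a label $\tau$ on the qubits $>k$, possibly $\tau=1$, set
$$
 \cL_\tau=\bigoplus_{\gs\in V_k^*}\cH^{\gs\tau}.
$$

\begin{lem}\label{lem:sectors}
We have $\cL_1=\cH_k$, and every $\cL_\tau$ is $E_k$--invariant.
\end{lem}

\begin{proof}
A vector fixed by a subgroup of $C$ has no component at a label whose orbit under that subgroup is infinite. Applying this to $C_{>k}$ gives $\cL_1=\cH_k$, which is $E_k$--invariant.

Let $\tau\ne1$ and $K=C^\tau\cap C_{>k}$. If $\tau'\notin\{1,\tau\}$ is a label on the qubits $>k$, choose $q$ on these qubits which commutes with $\tau$ but not with $\tau'$. For large $a$ the element $c_a(q)\in K$ takes $\tau'$ to $\tau'Z_a$, so the $K$--orbit of $\tau'$ is infinite. Hence the fixed space of $K$ is $\cL_1\oplus\cL_\tau\oplus\cH^\tau$. The group $E_k$ commutes with $K$, so it preserves this space. It preserves $\cL_1$, and it fixes $\cH^\tau$ pointwise by Lemma \ref{lem:tame}, applied to the complement of the support of $\tau$. Therefore it preserves $\cL_\tau$.
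\end{proof}

\subsection{The proof of Proposition \ref{prop:structure}}
Put $a=k+1$. For $x\in E_k$, denote by $A(x)$ and $B(x)$ its actions on $\cL_1$ and on $\cL_{Z_a}$. Thus $|x|=\|A(x)-1\|$. We first bound $B$, and then compare $A$ with $B$.

\begin{clm}\label{clm:B}
$\|B(x)-1\|\le\|x\|_N$.
\end{clm}

\begin{proof}
Let $\cK=\cH^{Z_1Z_a}$. For each $\gs\in V_k^*$ choose $F_\gs\in C_k$ which conjugates $Z_1$ to $\gs$. The map $\kappa\otimes e_\gs\mapsto F_\gs\kappa$ identifies $\cK\otimes\BC^N$ with $\cL_{Z_a}$, so $B(x)$ is an $N\times N$ matrix of operators on $\cK$. Similarly,
$$
 \kappa\otimes e_\gs\otimes e_{\gs'}\mapsto F_\gs\,(sF_{\gs'}s)\,\kappa
$$
embeds $\cK\otimes\BC^N\otimes\BC^N$ isometrically in $\cH$. Since $x$ commutes with $sF_{\gs'}s$, it acts on this space by the matrix $B(x)$ in the first index. The involution $s$ fixes the operator $Z_1Z_a$, so it acts trivially on $\cK$, and thus it simply exchanges the two indices. Hence, for $y\in E_k$, the element $sys$ acts by $B(y)$ in the second index.

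As $x$ and $sys$ commute, every entry of $B(x)$ commutes with every entry of $B(y)$. The adjoints of the entries of $B(x)$ are entries of $B(x^{-1})$. So all the entries lie in a commutative unital $C^*$--algebra. Each character $\chi$ of this algebra gives a homomorphism $\chi\circ B:E_k\to \mathrm{U}(N)$, and $\|B(x)-1\|=\sup_\chi\|\chi(B(x))-1\|$.
\end{proof}

Take $n=k$ in the definition of $\Pi$ and $\bar\Pi$, and let $\gs\in V_k^*$. The elements $c_a(p)$ with $p$ commuting with $\gs$ form a subgroup of index $2$ in $c_a(\cP_k)$, which acts trivially on $\cH^\gs\oplus\cH^{\gs Z_a}$. The other coset acts by a single involution, which exchanges the two summands. Therefore, on $\cL_1\oplus\cL_{Z_a}$, the operator $2\Pi-1$ is a unitary involution exchanging $\cL_1$ and $\cL_{Z_a}$. We use it to identify these two spaces. The element $X_a$ acts trivially on $\cL_1$, and by some unitary involution $J$ on $\cL_{Z_a}$. Writing $T(x)=A(x)B(x)^{-1}$, we obtain
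$$
 x(2\Pi-1)x^{-1}=\begin{pmatrix}0&T(x)\\T(x)^{-1}&0\end{pmatrix},\qquad
 2\bar\Pi-1=\begin{pmatrix}0&J\\J&0\end{pmatrix}.
$$
These operators commute by \eqref{eq:key}, which means that
\begin{equation}\label{eq:J}
 JT(x)J=T(x)^{-1}\qquad\text{for all }x\in E_k.
\end{equation}

Now let $\eta=\max(\|x\|_N,\|y\|_N)$. By Claim \ref{clm:B}, the operators $T(x)$, $T(y)$ and $T(xy)$ are within $\eta$, $\eta$ and $2\eta$ of $A(x)$, $A(y)$ and $A(x)A(y)$ respectively. Hence $\|T(x)T(y)-T(xy)\|\le4\eta$. Conjugating by $J$ and taking adjoints, we get from \eqref{eq:J} that $\|T(y)T(x)-T(xy)\|\le4\eta$. Thus $\|A(y)A(x)-T(xy)\|\le 6\eta$, and
$$
 |[x,y]|=\|A(x)A(y)-A(y)A(x)\|\le8\eta .
$$
This proves Proposition \ref{prop:structure}.\qed

\section{A contracting word}\label{sec:word}

We need a word which contracts every local cocycle, and whose values near the identity are under precise control. Let us say that $u\in G_k$ has \emph{depth} $d$ if
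$$
 u=\exp(iH),\qquad H=\alpha Z_1+H',\qquad |\alpha|=e^{-d},\qquad\|H'\|<|\alpha|,
$$
where $\alpha$ is real and $H'$ is a real combination of the labels in $V_k^*\setminus\{Z_1\}$. If $u$ has depth $d$, then $u^n$ has depth $d-\log n$.

\begin{prop}\label{prop:word}
There are $\Psi\in E_k$, an integer $\nu\ge2$ and a real number $\beta$ such that:
\begin{enumerate}
\item $\|b(\Psi^n)\|\le\frac12\|b(t)\|$ for every local cocycle $b$ and all $1\le n\le30\nu$.
\item If $u$ has depth $d$, and $d$ is large enough, then $\Psi(u)$ has a depth which differs from $\nu d+\beta$ by at most $\frac12$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F\in C_1$ permute the matrices $Z_1\mapsto X_1\mapsto Y_1\mapsto Z_1$ by conjugation. Define
$$
 x*y=F\,[x,FyF^{-1}]\,F^{-1},\qquad x^{*1}=x,\qquad x^{*(j+1)}=x^{*j}*x .
$$
In every unitary representation of $E_k$ we have
\begin{equation}\label{eq:comm}
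 \|x*y-1\|\le2\|x-1\|\,\|y-1\|\le 4\min(\|x-1\|,\|y-1\|).
\end{equation}
Moreover $b([x,y])=(yx)^{-1}\big((x-1)b(y)-(y-1)b(x)\big)$, so a local cocycle satisfies
\begin{equation}\label{eq:bcomm}
 \|b(x*y)\|\le|x|\,\|b(y)\|+|y|\,\|b(x)\|\qquad(x,y\in E_k).
\end{equation}

Let $t_0$ be the product, in some order, of the conjugates $qtq^{-1}$ over all $q\in V_k$ which commute with $Z_1$. By compactness there is $l$ such that every $M\in\mathrm{U}(N)$ satisfies $\|M^j-1\|\le\frac14$ for some $1\le j\le l$. Put
$$
 \Phi=\big(\cdots\big((t_0)^{*r}*(t_0^2)^{*r}\big)*\cdots\big)*(t_0^l)^{*r}.
$$
For each $\rho:E_k\to\mathrm{U}(N)$, one of the $l$ factors is mapped to within $2^{-r}$ of the identity, by \eqref{eq:comm}. Hence $\|\Phi\|_N\le4^l2^{-r}$. Fix $r$ so that $\|\Phi\|_N\le\frac1{64}$, and put $\Theta=\Phi*\Phi$.

Let $b$ be a local cocycle. By Proposition \ref{prop:structure} we have $|\Theta|\le\frac18$, and so $|\Theta^{*j}|\le\frac124^{-j}$. By \eqref{eq:bcomm},
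$$
 \|b(\Theta^{*(j+1)})\|\le\tfrac18\|b(\Theta^{*j})\|+\tfrac124^{-j}\|b(\Theta)\| .
$$
By induction, $\|b(\Theta^{*j})\|\le2^{1-j}\|b(\Theta)\|\le2^{1-j}L\|b(t)\|$, where $L$ is the number of occurrences of $t^{\pm1}$ in $\Theta$. Choose $j$ so large that $\nu=2rlj$ satisfies $30\nu\,2^{1-j}L\le\frac12$, and put $\Psi=\Theta^{*j}$. Then (1) holds, since $\|b(\Psi^n)\|\le n\|b(\Psi)\|$.

For (2), let $u=\exp(iH)$ be as in the definition of depth. Averaging over the conjugations by the labels which commute with $Z_1$ kills every label except $1$ and $Z_1$. Thus $t_0(u)=\exp(i2^{2k-1}\alpha Z_1+O(\alpha^2))$. Suppose that for $h=1,2$ we have
$$
 x_h(u)=\exp\big(i\kappa_h\alpha^{\nu_h}Z_1+O(|\alpha|^{\nu_h+1})\big).
$$
Since $[iZ,iX]=-2iY$ in the Lie algebra, $(x_1*x_2)(u)$ has the same form, with exponent $\nu_1+\nu_2$ and coefficient $-2\kappa_1\kappa_2$. It follows that
$$
 \Psi(u)=\exp\big(i\kappa\alpha^\nu Z_1+O(|\alpha|^{\nu+1})\big)
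$$
for a real constant $\kappa\ne0$, uniformly in $H'$. This gives (2) with $\beta=-\log|\kappa|$.
\end{proof}

The freedom in the exponent $n$ allows us to reach any prescribed depth. Put $\delta=1/(2\nu)$ and $\varphi(d)=\nu d+\beta-\log(10\nu)$. Fix $d_0\ge\log(2\cdot4^k)$ such that for all $d\ge d_0$ part (2) of the proposition applies and $\varphi(d)\ge d+1$.

\begin{lem}\label{lem:steer}
Let $d\ge d_0+1$. If $u$ has a depth within $\delta$ of $d$, then for some $1\le n\le30\nu$ the element $\Psi(u)^n$ has a depth within $\delta$ of $\varphi(d)$.
\end{lem}

\begin{proof}
The element $\Psi(u)$ has depth $\varphi(d)+\log x$, where $|\log x-\log(10\nu)|\le\nu\delta+\frac12=1$. Thus $3\nu\le x\le28\nu$, and the nearest integer $n$ to $x$ satisfies $|\log(x/n)|\le\delta$.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}

For a finite dimensional unitary representation $\pi$ of $G_m$ and for $u\in G_k$, let
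$$
 \gl_\pi(u)=\min\{\|\pi(u)v-v\|^2:\ \|v\|=1,\ v\text{ is fixed by }C_m\},
$$
and let $\gl_\pi(u)=\infty$ if there is no such $v$. If $x\in E_k$ is a word with $\ell\ge1$ occurrences of $t^{\pm1}$, the triangle inequality gives $\gl_\pi(x(u))\le\ell^2\gl_\pi(u)$. We will show that for the words $\Psi^n$ the factor $\ell^2$ can be dropped.

\subsection{Minimizing vectors give local cocycles}

\begin{lem}\label{lem:mix}
Let $m\ge5Mk$, where $M\ge2$. Let $\xi$ be a vector in a unitary representation of $C_m$ which is fixed by $C_{\{k+1,\ldots,m\}}$ and is orthogonal to the $C_m$--invariant vectors. Then $\langle s\xi,\xi\rangle\le16\|\xi\|^2/M$.
\end{lem}

\begin{proof}
Assume that $\|\xi\|=1$, and put $\kappa=\langle s\xi,\xi\rangle$, which is real. The vector $g\xi$ depends only on the image under $g$ of the standard $k$--frame, so every $k$--frame determines a vector. Two commuting $k$--frames form a $2k$--frame, and hence their vectors have inner product $\kappa$.

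For a family $\cF$ of $M$ mutually commuting $k$--frames, let $\xi_\cF$ be the average of their vectors. Then $\|\xi_\cF\|^2=\kappa+(1-\kappa)/M\ge\kappa$. If $\cF'$ is another such family which commutes with $\cF$, then $\|\xi_\cF-\xi_{\cF'}\|^2=2(1-\kappa)/M\le4/M$.

Let $g\in C_m$. The labels commuting with both $\cF$ and $g\cF$ form a subspace of $V_m$ of codimension at most $4Mk$. It contains a non-degenerate subspace of dimension at least $2m-8Mk\ge2Mk$. Hence some family $\cF'$ commutes with both $\cF$ and $g\cF$, and $\|g\xi_\cF-\xi_\cF\|\le4/\sqrt M$. Averaging over $g$ we get $\|\xi_\cF\|\le4/\sqrt M$.
\end{proof}

\begin{prop}\label{prop:monotone}
There are $m_0$ and $\gl_0>0$, depending only on $k$, with the following property. If $m\ge m_0$, $\pi$ is a finite dimensional unitary representation of $G_m$, and $u\in G_k$ satisfies $\gl_\pi(u)\le\gl_0$, then
$$
 \gl_\pi(\Psi(u)^n)\le\gl_\pi(u)\qquad\text{for all }1\le n\le30\nu .
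$$
\end{prop}

\begin{proof}
Otherwise there is a sequence of counterexamples $(m_j,\pi_j,u_j)$, all with the same $n$, such that $m_j\to\infty$ and $\gl_j:=\gl_{\pi_j}(u_j)\to0$. Necessarily $\gl_j>0$. Let $v_j$ be a minimizing vector. For $x\in E$ and large $j$, set
$$
 b_j(x)=\gl_j^{-1/2}\big(\pi_j(x(u_j))v_j-v_j\big).
$$
The norm of $b_j(x)$ is bounded by the number of occurrences of $t^{\pm1}$ in $x$. So the $b_j$ define a cocycle $b$ of $E$ in an ultraproduct of the representations $x\mapsto\pi_j(x(u_j))$. It vanishes on $C$, and $b(t)$ is fixed by $C_{>k}$. Moreover $\|b(t)\|=1$ and $\|b(\Psi^n)\|\ge1$. By Proposition \ref{prop:word}, we reach a contradiction once we show that $b$ is local, that is, that $sts$ fixes $b(t)$.

Let us suppress $\pi_j$ and the index $j$. Put $\Delta=(u-1)^*(u-1)$ and $\zeta=\gl^{-1/2}\Delta v$, so that $\|\zeta\|\le2$. Since $v$ is a minimizer, the projection of $\Delta v$ to the $C_m$--invariant vectors is $\gl v$. Thus $\xi=\zeta-\gl^{1/2}v$ satisfies the assumptions of Lemma \ref{lem:mix} with $M=\lfloor m/5k\rfloor$, and $\|\xi\|\le2$. As $u$ commutes with $sus$, and $sv=v$, we have
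$$
 \gl^{-1}\|(sus-1)(u-1)v\|^2=\gl^{-1}\langle s\Delta s\,v,\Delta v\rangle=\langle s\zeta,\zeta\rangle
 =\langle s\xi,\xi\rangle+\gl\le\frac{64}M+\gl .
$$
The right hand side tends to $0$ along the sequence, so $sts$ fixes $b(t)$.
\end{proof}

\subsection{The scale of a representation}
Let $\pi$ be a non-trivial irreducible representation of $G_m$, and put $R=\|d\pi(iZ_1)\|$. The operator $d\pi(iZ_1)$ is nonzero and its eigenvalues lie in $i\BZ$, so $R\ge1$.

\begin{lem}\label{lem:casimir}
If $u\in G_k$ has a depth within $\delta$ of $\log R+d_0+1$, then $\gl_\pi(u)\ge c_14^{-m}$, where $c_1=\frac14e^{-2d_0-4}$.
\end{lem}

\begin{proof}
Write $u=\exp(iH)$ as in the definition of depth, with $H=\sum_{\gs\in V_k^*}x_\gs\gs$ and $x_{Z_1}=\alpha$. Then $|x_\gs|\le2|\alpha|$ and $e^{-d_0-2}\le|\alpha|R\le e^{-d_0}$. All non-trivial labels are conjugate, so $\|d\pi(iH)\|\le2\cdot4^k|\alpha|R\le1$. By the spectral theorem, $\|\pi(u)v-v\|\ge\frac12\|d\pi(iH)v\|$ for every $v$.

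Let $v$ be a unit vector fixed by $C_m$. The vectors $d\pi(i\gs)v$, $\gs\in V_m^*$, lie in distinct eigenspaces of $V_m$, so they are orthogonal. They all have the same norm, since $C_m$ permutes them transitively up to sign. The Casimir operator $-\sum_{\gs\in V_m^*}d\pi(i\gs)^2$ is a scalar, and it dominates $-d\pi(iZ_1)^2$, so it is at least $R^2$. Hence $\|d\pi(iZ_1)v\|^2\ge4^{-m}R^2$, and
$$
 \|\pi(u)v-v\|^2\ge\tfrac14\alpha^2\|d\pi(iZ_1)v\|^2\ge c_14^{-m}.\qedhere
$$
\end{proof}

\subsection{The end of the proof}
Let $I=[d_0+1,\varphi(d_0+1)]$ and let $U\in\Omega$. Since $\langle C_k,U\rangle$ is dense in $G_k$, there are finitely many words $x\in E_k$ such that every $d\in I$ is at distance less than $\delta$ from the depth of one of the elements $x(U)$. The same words work in a neighborhood of $U$. As $\Omega$ is compact, we may assume that all the words involved have at most $\ell$ occurrences of $t^{\pm1}$, where $\ell$ depends only on $\Omega$.

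Let $m\ge m_0$, let $\pi$ be a non-trivial irreducible representation of $G_m$, and suppose that $\ell^2\gl_\pi(U)\le\gl_0$. The intervals $\varphi^h(I)$, $h\ge0$, cover $[d_0+1,\infty)$. So we can write
$$
 \log R+d_0+1=\varphi^h(d),\qquad d\in I .
$$
Choose $u_0=x(U)$ with a depth within $\delta$ of $d$. Then $\gl_\pi(u_0)\le\ell^2\gl_\pi(U)\le\gl_0$. Applying Lemma \ref{lem:steer} and Proposition \ref{prop:monotone} $h$ times, we obtain elements $u_1,\ldots,u_h\in G_k$ such that $u_j$ has a depth within $\delta$ of $\varphi^j(d)$ and $\gl_\pi(u_j)\le\gl_\pi(u_{j-1})$. By Lemma \ref{lem:casimir},
$$
 c_14^{-m}\le\gl_\pi(u_h)\le\ell^2\gl_\pi(U).
$$
So in all cases $\gl_\pi(U)\ge c_2^2\,4^{-m}$, where $c_2^2=\ell^{-2}\min(\gl_0,c_1)<1$.

By the Peter--Weyl theorem, $\|U\cdot f_0-f_0\|\ge c_22^{-m}\|f_0\|$ for every $C_m$--invariant $f_0\in L^2_0(G_m)$. Finally, let $f\in L^2_0(G_m)$ be a unit vector which is moved at most $\gep$ by every element of $C_m\cup\{U\}$, and let $f_0$ be its average over $C_m$. Then $\|f-f_0\|\le\gep$, so $c_22^{-m}(1-\gep)\le\|U\cdot f_0-f_0\|\le3\gep$. Hence $\gep\ge\frac14c_22^{-m}$, and Theorem \ref{thm:main} follows.\qed

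\begin{rems}
(1) The preimage of $\langle C_m,U\rangle$ in $\mathrm{SU}(2^m)$ contains the finite center, so it has a spectral gap as well.

(2) Gelander \cite[Theorem 1.1]{Gelander} proved that for $n\ge3$ the generating $n$--tuples of an $(n-1)$--generated dense subgroup of a compact connected Lie group $G$ are dense in $G^n$. The group $C_m$ is generated by three elements, since $\mathrm{Sp}(V_m)$ is generated by two and acts irreducibly on $V_m$. Thus for $n\ge5$ and $m$ large, every $n$--tuple in $G_m$ is a limit of tuples which generate the group $\Gamma_\theta$ of Corollary \ref{cor:transc}.

(3) For $d\ge3$, the compact $p$--adic groups $\mathrm{SL}_d(\BZ_p)$ contain transcendental subgroups with a spectral gap, because the elementary group $\mathrm{EL}_d(\BZ[x])$ has property (T) (see \cite{EJ}). That route is closed in compact Lie groups, where Kazhdan subgroups are locally rigid and have algebraic traces. In our proof, relation \eqref{eq:key} plays the role of the Steinberg relations.

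(4) We have not tried to optimize the factor $2^{-m}$. The case $m=m_0$ of Theorem \ref{thm:main} already shows that a vector which is almost invariant under the Clifford group and $U$ is almost invariant under the whole circle $\{e^{i\theta Z_1}\}$. So the dependence on $m$ is no worse than for random Pauli rotations with continuous angles, for which see \cite{BH}.

(5) Proposition \ref{prop:monotone} was proved by compactness and gives no value for $m_0$. It would be interesting to know the least number of spare qubits needed. The case $m=k=1$ is close in spirit to the conjecture of \cite{GJS}, and our argument says nothing about it.
\end{rems}

\end{document}
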